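\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\Sym{\mathfrak{S}}
\def\tB{\widetilde{B}}
\def\tU{\widetilde{U}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{\bf Local topology of discriminants of zero-dimensional
complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the fundamental group of the complement to the discriminant
in the versal deformation of any zero-dimensional complete intersection.
If the embedding dimension is at least two, this group depends only on
the length $\mu$: it is the quotient of the braid group $B_\mu$ by a
single commutation relation, and it contains $\Z^\mu$ with finite index.
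As applications we settle the $K(\pi,1)$ problem for these singularities
and compute the local fundamental group of the complement to the
discriminant of every finitely determined germ
$(\C^n,0)\to(\C^n,0)$ with $n\ge 3$.
\end{abstract}

\section{Introduction}

The complement to the discriminant in a versal deformation is one of the
basic spaces attached to an isolated singularity. For a simple
hypersurface singularity its fundamental group is an Artin group
(cf. \cite{B1}) and its higher homotopy groups vanish (cf. \cite{De}).
To describe this group for other singularities, and to decide when the
complement is a $K(\pi,1)$, are problems going back to the early
seventies (cf. \cite{B2}). The group has been computed in special
families, for instance for Brieskorn--Pham polynomials in \cite{Lon}.

Both problems make sense for complete intersections, and they are already
non trivial in dimension zero. The point $x^\mu=0$ gives the braid group
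$B_\mu$ and an aspherical complement, while Kn\"orrer \cite{K} found that
the complement is not aspherical for the point $x^2=y^2=0$. We know of no
general description beyond such examples. Here we solve both problems for
{\it all} zero-dimensional complete intersections.

Our notation is as follows. Let $f:(\C^r,0)\to(\C^r,0)$ be a finite map
germ with $df(0)=0$ and let $X_0=f^{-1}(0)$, with its non reduced
structure. Thus $r$ is the embedding dimension of $X_0$; its length is
denoted by $\mu$. Let $S$ be a small ball in the base of a versal
deformation of $X_0$, let $\Delta\subset S$ be the discriminant, and put
$$U=S\setminus\Delta,\qquad G=\pi_1(U).$$
For $\mu\ge4$ let $\tB_\mu$ be the quotient of
$B_\mu=\langle\sigma_1,\dots,\sigma_{\mu-1}\rangle$ by the relation
\begin{equation}\label{rel}
[\,\sigma_3,\ \sigma_2^2\sigma_1\sigma_2^{-2}\,]=1 .
\end{equation}
Our main result, Theorem \ref{main}, says that $G\cong\tB_\mu$ as soon as
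$r\ge2$. No homogeneity or genericity of $f$ is assumed.

Section 2 is algebraic. The group $\tB_\mu$ was introduced by Moishezon
and Teicher in their study of branch curves of projective surfaces
(cf. \cite{MT}, \cite{T}). We show that a half twist in this group is
determined by a transposition and an integer, and we recover from this
the known structure of the group.

In Section 3 we attach a transposition and an integer to each meridian of
$\Delta$, by following the argument of the Jacobian at the points of the
fiber. Winding numbers of this kind were used for branch curves in
\cite{ADKY}. With the help of the residue pairing we reduce the main
theorem to the assertion that these data classify the meridians, and we
check this assertion for the points $xy=x^2+y^b=0$.

The general case is treated in Section 4. We use the technique of Nori
\cite{N}, who obtains relations in a fundamental group from the fact that
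the group is carried by a neighbourhood of a subvariety. Its local form,
based on the Lefschetz theorem for links, was used by Dimca and Libgober
\cite{DL} to extend a case of the L\^e--Saito theorem \cite{LS}. In those
papers the subvariety is a component of a divisor having normal crossings
in codimension one. A discriminant has cusps, and we work instead along
the locus of points of corank at least two, in a space of pairs of points
of the fiber.

In the last section we deduce that $U$ is aspherical only for $r=1$, and
we pass from versal deformations to finitely determined map germs.

\section{Half twists in the group $\tB_\mu$}

Let $W=\Z^\mu\rtimes\Sym_\mu$ and let $e_1,\dots,e_\mu$ be the standard
basis of $\Z^\mu$. For $i\ne j$ set
$$R_{ij}=\{\,(ke_i+(1-k)e_j,\ (ij))\ :\ k\in\Z\,\},\qquad
R=\bigcup_{i<j}R_{ij}.$$
The set $R$ is stable under conjugation in $W$. The square of any element
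of $R_{ij}$ is the translation $e_i+e_j$, and conjugation by a translation
$v$ replaces $k$ by $k+v_i-v_j$. The rule
$\sigma_i\mapsto(e_i,(i,i+1))$ respects the braid relations and
(\ref{rel}), so it defines a morphism $\rho_0:\tB_\mu\to W$. By a
{\it half twist} we mean a conjugate of $\sigma_1$.

\begin{thm}\label{algebra}
Let $\mu\ge4$.

(i) The half twists of $\tB_\mu$ lying over the transposition $(12)$ are
the elements $\gamma_k=\sigma_2^{2k}\sigma_1\sigma_2^{-2k}$, $k\in\Z$.
The morphism $\rho_0$ maps the set of all half twists bijectively onto
$R$.

(ii) The kernel of $\rho_0$ is generated by $c=[\sigma_1^2,\sigma_2^2]$.
This element is central and $c^2=1$.
\end{thm}

\begin{proof}
The identity
$\sigma_1\sigma_2^2\sigma_1\sigma_2^2=\sigma_2^2\sigma_1\sigma_2^2\sigma_1$
of $B_3$ gives
\begin{equation}\label{rec}
\gamma_{k-1}\gamma_k=\gamma_k\gamma_{k+1}\qquad(k\in\Z).
\end{equation}
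Hence every $\gamma_k$ lies in the subgroup generated by $\gamma_0$ and
$\gamma_1$. By (\ref{rel}), $\sigma_3$ commutes with all the $\gamma_k$.

Put $w=\sigma_1\sigma_3$ and $y=w\sigma_2w^{-1}$. Conjugation by
$\sigma_1\sigma_2^{-1}$ takes $\gamma_1$ to $\sigma_2$ and $\sigma_3$ to
$y$, so $\sigma_2$ commutes with $y$. The identity
$\sigma_2w\sigma_2w=w\sigma_2w\sigma_2$ of $B_4$ reads
$\sigma_2yw^2=yw^2\sigma_2$. Therefore $w^2=\sigma_1^2\sigma_3^2$ commutes
with $\sigma_2$, and hence with all the $\gamma_k$. It follows that
$\gamma_0^2=w^2\sigma_3^{-2}$ commutes with all the $\gamma_k$, and by
conjugation so does every $\gamma_j^2$. Now (\ref{rec}) gives
$\gamma_k\gamma_{k\pm1}\gamma_k^{-1}=\gamma_{k\mp1}$, and induction on
$|k|$ gives $\gamma_0\gamma_k\gamma_0^{-1}=\gamma_{-k}$.

The set $\{\gamma_k\}$ is thus stable under conjugation by
$\sigma_1,\sigma_2^2,\sigma_3,\dots,\sigma_{\mu-1}$. These elements
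generate the group of braids whose permutation preserves $\{1,2\}$, and
any half twist over $(12)$ is conjugate to $\sigma_1$ by such a braid.
This proves the first claim of (i). As $\rho_0(\sigma_2^2)=e_2+e_3$, the
map $k\mapsto\rho_0(\gamma_k)$ is a bijection $\Z\to R_{12}$. The other
transpositions are obtained by conjugation.

By (i), an element $g$ commutes with a half twist $\gamma$ if and only if
$\rho_0(g)$ commutes with $\rho_0(\gamma)$. In particular
$\ker\rho_0$ is central. Let $P=\rho_0^{-1}(\Z^\mu)$. This is the image of
the pure braid group, so it is generated by the squares of half twists.
The commutator of two elements of $P$ is central, depends only on their
images in $\Z^\mu$, and is unchanged when a permutation is applied to both
images. For the images $e_i+e_j$ and $e_k+e_l$ it is trivial if the pairs
$\{i,j\}$ and $\{k,l\}$ are equal or disjoint. Otherwise it equals $c$, in
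whichever order the two pairs are taken. Hence $c=c^{-1}$ and
$P/\langle c\rangle$ is abelian.

The half twists over $(ij)$ are conjugate under $P$, so their squares have
a common class $A_{ij}\in P/\langle c\rangle$. For distinct $i,j,k,l$, an
element of $P$ with image $e_i+e_j+e_k+e_l$ commutes with the half twists
over $(jk)$. Conjugating by one of them, we get
$$A_{ij}A_{kl}=A_{ik}A_{jl}.$$
These relations show that $P/\langle c\rangle$ is generated by the $\mu$
elements $A_{12},\dots,A_{1\mu},A_{23}$. Their images in $\Z^\mu$ are
linearly independent. So $P/\langle c\rangle\to\Z^\mu$ is injective, which
proves (ii).
\end{proof}

The structure described in (ii) is due to Moishezon and Teicher
(cf. \cite{T}). The fact that $c\ne1$ will also follow from the proof of
Proposition \ref{reduction}.

\section{Fundamental group of the complement (the series $I_{2,b}$)}

We return to the point $X_0$ and identify germs with good
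representatives. A versal deformation is the product of a miniversal one
with a smooth germ, so $G$ does not depend on its choice. We write the
deformation as $f_s(x)=0$ with $s\in S$, denote its fibers by $X_s$, and
put $J_s=\det df_s$. Two standard facts will be used
(cf. \cite{Lo}, Chapters 4 and 6).

\medskip
({\bf F1}) The hypersurface $\Delta$ is irreducible. The fiber over a
general point of $\Delta$ consists of one double point and $\mu-2$ simple
points.

\medskip
({\bf F2}) For $s\in S$, the germ $(S,s)$ maps submersively onto the
product of the miniversal bases of the points of $X_s$. In particular the
local fundamental group of $U$ at $s$ is the product of the groups $G$
attached to these points.

\medskip
A {\it meridian} is the class of a loop which runs along a path towards a
smooth point of $\Delta$, turns once positively around $\Delta$, and comes
back. The meridians generate $G$. By (F1) they form one conjugacy class
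and act on the fiber by transpositions. The total space of the deformation
is smooth and connected, so $G$ acts transitively on the fiber, and hence
through the whole of $\Sym_\mu$.

Consider the covering of $U$ whose fiber over $s$ is
$$\{\,(x,\lambda)\ :\ x\in X_s,\ \ \exp(2\pi\sqrt{-1}\,\lambda)=J_s(x)\,\}.$$
This fiber consists of $\mu$ copies of $\Z$, and the monodromy commutes
with $\lambda\mapsto\lambda+1$. We obtain a morphism
$$\rho:G\to W,$$
well defined up to conjugacy. A change of coordinates or of equations, or
the elimination of a variable, multiplies the Jacobian by a unit, and so
does not affect $\rho$. We shall often view $G$ as the group of deck
transformations of the universal cover $\tU$. On $\tU$ the points
$x_1,\dots,x_\mu$ of the fiber and the corresponding logarithms
$\lambda_1,\dots,\lambda_\mu$ are single valued.

Near a double point the family is $x^2=t$, with Jacobian $2x$. So a
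meridian interchanges two points $x_i,x_j$, increases
$\lambda_i+\lambda_j$ by one, and leaves the remaining sheets fixed. In
other words $\rho$ sends meridians into $R$. We consider the following
condition on $X_0$.

\medskip
({\bf C}) The morphism $\rho$ maps the set of meridians bijectively onto
$R$.

\medskip
By conjugation, it is enough to check that the meridians over $(12)$ are
mapped bijectively onto $R_{12}$.

\begin{prop}\label{reduction}
If $\mu\ge4$ and (C) holds, then $G\cong\tB_\mu$, the meridians
corresponding to the half twists. Moreover $c\ne1$.
\end{prop}

\begin{proof}
Let $g_i$ be the meridian with $\rho(g_i)=\rho_0(\sigma_i)$. Each defining
relation of $\tB_\mu$ can be written as an equality between two conjugates
of generators. Substituting $g_i$ for $\sigma_i$ gives two meridians with
the same image in $W$, and these are equal by (C). So there is a morphism
$\varphi:\tB_\mu\to G$ with $\rho\varphi=\rho_0$. By (C) and Theorem
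\ref{algebra}(i) its image contains all meridians, so $\varphi$ is onto.
By Theorem \ref{algebra}(ii) it remains to see that $\varphi(c)\ne1$.

The algebras $\mathcal O(X_s)$ form a vector bundle of rank $\mu$ on $S$.
The residue pairing is a symmetric bilinear form on this bundle which is
non degenerate at {\it every} point of $S$. Over $U$ it is given by
$$\langle a,b\rangle=\sum_{x\in X_s}\frac{a(x)b(x)}{J_s(x)}$$
(cf. \cite{GH}, Chapter 5, \S1). As $S$ is contractible, the bundle has a
continuous orthonormal frame. On $\tU$ there is a second orthonormal
frame, formed by the functions $\exp(\pi\sqrt{-1}\,\lambda_i)\,\delta_i$,
where $\delta_i$ is the characteristic function of $x_i$. We make the two
frames agree at one point. Comparing them, we get a map
$$\Phi:\tU\to SO_\mu(\C),\qquad \Phi(g\tilde u)=\Phi(\tilde u)\,m(g)^{-1},$$
where $m$ is a morphism from $G$ to the group of signed permutation
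matrices. Since $\tU$ is simply connected, $\Phi$ lifts to
$\mathrm{Spin}_\mu(\C)$, and the same formula then lifts $m$ to a morphism
$G\to\mathrm{Spin}_\mu(\C)$. Now
$$m(g_1^2)=\mathrm{diag}(-1,-1,1,1,\dots),\qquad
m(g_2^2)=\mathrm{diag}(1,-1,-1,1,\dots).$$
The lifts of these matrices to the Clifford algebra are $\pm e_1e_2$ and
$\pm e_2e_3$, which anticommute. Hence $\varphi(c)=[g_1^2,g_2^2]\ne1$.
\end{proof}

The last step is a topological form of the relation between trace forms
and spin extensions found by Serre \cite{Se}.

\begin{prop}\label{series}
For $b\ge2$, the point $I_{2,b}:\ xy=x^2+y^b=0$ satisfies (C).
\end{prop}

\begin{proof}
Here $\mu=b+2$, and a miniversal deformation is
$$xy=t,\qquad x^2+\alpha x+y^b+\beta_1y^{b-1}+\dots+\beta_b=0 .$$
It is weighted homogeneous with positive weights, so we may take
$S=\C^\mu$. For $t\ne0$ we eliminate $x$ and obtain
$$y^\mu+\beta_1y^{\mu-1}+\dots+\beta_by^2+\alpha t\,y+t^2=0 .$$
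Thus $U\cap\{t\ne0\}$ is the double cover of the space of $\mu$-point
subsets of $\C^*$ given by a square root of the constant term. The braid
group of $\C^*$ is generated by $\sigma_1,\dots,\sigma_{\mu-1}$ and the
loop $\theta$ taking the first point once around the origin. The element
$\theta$ commutes with $\sigma_i$ for $i\ge2$ and with
$\omega=\theta\sigma_1\theta\sigma_1$. The double cover corresponds to the
words of even degree in $\theta$. So $\pi_1(U\cap\{t\ne0\})$, and with it
its quotient $G$, is generated by
$$\sigma_1,\dots,\sigma_{\mu-1},\qquad
\sigma'=\theta\sigma_1\theta^{-1},\qquad\theta^2 .$$
The $\sigma_i$ are meridians of $\Delta$.

Let $t$ describe a small circle around $0$, the other parameters being
general and fixed. This loop is contractible in $U$. Two of the roots $y$
are asymptotic to $t/\xi$, where $\xi^2+\alpha\xi+\beta_b=0$. They turn
once around the origin together, while the other roots stay almost fixed.
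The braid obtained is conjugate to $\omega$. Since $\theta$ commutes with
$\omega$, the conjugating braid can be taken of even degree. Hence in $G$
we have $1=\omega=\sigma'\theta^2\sigma_1$, that is
$\theta^2=(\sigma_1\sigma')^{-1}$.

In particular $\sigma_1\sigma'$ commutes with $\sigma_2$. Both $\sigma_1$
and $\sigma'$ satisfy the braid relation with $\sigma_2$, so
$$\sigma_2^{-1}\sigma'\sigma_2=\sigma'\sigma_2\sigma'^{-1}
=\sigma_1^{-1}\sigma_2\sigma_1=\sigma_2\sigma_1\sigma_2^{-1}.$$
Therefore $\sigma'=\sigma_2^2\sigma_1\sigma_2^{-2}$, and $G$ is generated
by the $\sigma_i$. As $\sigma'$ commutes with $\sigma_3$, relation
(\ref{rel}) holds, so $G$ is a quotient of $\tB_\mu$. By Theorem
\ref{algebra}(i), the meridians over $(12)$ are the images of the
$\gamma_k$. Since $\rho(\sigma_1)\in R_{12}$ and
$\rho(\sigma_2^2)=e_2+e_3$, the map $k\mapsto\rho(\gamma_k)$ is a
bijection onto $R_{12}$. This gives (C).
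\end{proof}

\section{Fundamental group of the complement (general case)}

In this section $X_0$ is any zero-dimensional complete intersection of
embedding dimension $r\ge2$. Note that then $\mu\ge2^r\ge4$. We shall use
the local Lefschetz theorem of Hamm--L\^e and Goresky--MacPherson in the
following form (cf. \cite{HL} and \cite{GM}, Part II, 1.3).

\medskip
({\bf L}) Let $D$ be a proper analytic subgerm of $(\C^m,0)$ and let
$H\subset\C^m$ be any linear subspace of dimension $h\ge2$. Let $H_\delta$
be the $\delta$-neighbourhood of $H$ and $\Sigma_\epsilon$ the sphere of
radius $\epsilon$. For $0<\delta\ll\epsilon\ll1$ the space
$(\Sigma_\epsilon\cap H_\delta)\setminus D$ is connected, and
$$\pi_1\big((\Sigma_\epsilon\cap H_\delta)\setminus D\big)\to
\pi_1(\Sigma_\epsilon\setminus D)$$
is surjective. It is bijective if $h\ge3$.

\medskip
No genericity of $H$ is required, and $H$ may be contained in $D$.

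\begin{thm}\label{main}
Let $X_0$ be a zero-dimensional complete intersection germ of length $\mu$
and embedding dimension at least two. Then
$$\pi_1(S\setminus\Delta)\cong\tB_\mu
=B_\mu\big/\big\langle\!\big\langle\,
[\sigma_3,\sigma_2^2\sigma_1\sigma_2^{-2}]\,
\big\rangle\!\big\rangle,$$
and the meridians correspond to the half twists. The kernel of $\rho$ is
central of order two.
\end{thm}

\begin{proof}
By Theorem \ref{algebra} and Proposition \ref{reduction} it is enough to
verify (C). We use the deformation $f_s=f+s$, where $s$ runs through a
small ball $S$ in the space of polynomial maps $\C^r\to\C^r$ of degree at
most $\mu$. It is versal. The fiber $X_s$ is the zero scheme of $f_s$ in a
fixed small ball $\Omega\subset\C^r$.

\medskip
{\it Step 1. A space of pairs.} Let $\mathrm{Fl}$ be the manifold of flags
$L\subset\Pi\subset\C^r$ with $\dim L=1$ and $\dim\Pi=2$. Let $M$ be the
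set of tuples $(s,x,L,\Pi,u)$ with $s\in S$, $(L,\Pi)\in\mathrm{Fl}$,
$u\in L$ and $x,x+u\in\Omega$, such that
$$f_s(x)=0,\qquad \int_0^1 df_s(x+\tau u)|_L\ d\tau=0 .$$
For $u\ne0$ this says that $x$ and $x+u$ are two points of $X_s$. For
$u=0$ it says that $x\in X_s$ and $L\subset\ker df_s(x)$. Set
$$T=\{\,u=0,\ \ df_s(x)|_\Pi=0\,\}\subset M .$$
The equations involving $f_s$ can be solved for coefficients of $s$ of
degree at most one. So $M$ is a manifold, $T$ is a submanifold, and
$\{u\ne0\}$ is dense in $M$. The projection $M\to S$ is proper. Since
$df(0)=0$, its fiber $M_0$ over the origin is a copy of $\mathrm{Fl}$, and
$M_0\subset T$.

Let $D\subset M$ be the preimage of $\Delta$. It is nowhere dense, because
$\dim M=\dim S+r-2$ and the fibers of $\{u\ne0\}\to S$ have dimension
$r-2$. The complement $M\setminus D$ is a $\P^{r-2}$-bundle over the
covering of $U$ formed by the ordered pairs of distinct points of the
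fiber. Let $\widetilde M$ be the $\P^{r-2}$-bundle over $\tU$ formed by
the planes $\Pi$ containing $x_2-x_1$. Putting $x=x_1$ and $u=x_2-x_1$, we
get a covering map
$$q:\widetilde M\to M\setminus D .$$

\medskip
{\it Step 2. The singularities along $T$.} Let $Z\subset T$ be the closed
analytic subset on which the germ $(X_s,x)$ has length at least $6$. We
claim that $Z$ has codimension at least two in $T$, and that $(X_s,x)$ is
of type $I_{2,2}$ or $I_{2,3}$ on $T\setminus Z$.

On $T$ the $3$-jet of $f_s$ at $x$ varies freely, subject only to
$f_s(x)=0$ and $df_s(x)|_\Pi=0$. The corank of $df_s(x)$ exceeds two where
an $r\times(r-2)$ matrix drops rank. This happens in codimension three,
and the length is then at least $8$. Elsewhere we can eliminate $r-2$
variables. We are left with two equations of order at least two in two
variables $\xi,\eta$, whose $3$-jets again vary freely. Their quadratic
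parts are linearly dependent in codimension two, and the length is then at
least $6$. If they are independent, some combination of them is non
degenerate, and by the Morse lemma we may take the first equation to be
$\xi\eta$. The second one can then be reduced to $\xi^2+\eta^b$, after
exchanging the variables if necessary. The length is $b+2$. The condition
$b\ge3$ is the vanishing of the resultant of the quadratic parts, and
$b\ge4$ requires in addition the vanishing of one cubic coefficient. This
proves the claim.

\medskip
{\it Step 3. A section over $T\setminus Z$.} For $N\subset M$ open, let
$\F(N)$ be the set of locally constant functions on $q^{-1}(N\setminus D)$
with values in the set of subsets of $G$. This defines a sheaf $\F$ on
$M$. If $N$ is connected, so is $N\setminus D$, and every component of
$q^{-1}(N\setminus D)$ maps onto it. Hence a section over $N$ is
determined by its values on any one fiber of $q$, and in particular by any
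one of its germs. Consequently:

\medskip
($*$) Two sections of $\F$ over a connected subset of $M$ which have the
same germ at one point are equal.

\medskip
Recall also that a section of a sheaf over a subset of a manifold extends
to a neighbourhood of that subset.

Let $z=(s,x,L,\Pi,0)\in T\setminus Z$, and let $V$ be a small ball about
$s$ in $S$. Take a point of $\widetilde M$ whose image is close to $z$,
and let $\tilde u\in\tU$ be the point under it. Then $\tilde u$ lies over
$V$, and $x_1(\tilde u)$, $x_2(\tilde u)$ are close to $x$. Lifting loops
at $\tilde u$ gives a morphism $\pi_1(V\setminus\Delta)\to G$. Let
$\Lambda(\tilde u)\subset G$ be the image of the set of those meridians of
$\pi_1(V\setminus\Delta)$ which interchange $x_1$ and $x_2$. This is a
locally constant function of $\tilde u$.

By (F2), these meridians all come from the factor attached to $(X_s,x)$.
By Step 2 and Proposition \ref{series}, this germ satisfies (C). Hence
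\begin{equation}\label{bij}
\rho\ \text{ maps }\ \Lambda(\tilde u)\ \text{ bijectively onto }\ R_{12}.
\end{equation}
Let $z'\in T\setminus Z$ be close to $z$, and let $\Lambda'$ be defined
near $z'$ by means of a ball $V'\subset V$. Then
$\Lambda'(\tilde u)\subset\Lambda(\tilde u)$. Both sets satisfy
(\ref{bij}), so they are equal. The germs just constructed therefore form
a section $\Lambda$ of $\F$ over $T\setminus Z$.

Let $G_{12}\subset G$ be the subgroup fixing $x_1$ and $x_2$. It acts on
the fibers of $q$, and by construction
\begin{equation}\label{equiv}
\Lambda(g\tilde u)=g\,\Lambda(\tilde u)\,g^{-1}\qquad(g\in G_{12}).
\end{equation}

\medskip
{\it Step 4. Extension across $Z$.} Let $z\in Z$. Choose coordinates on
$M$, centered at $z$, in which $T$ is linear. By Step 2 there is a
two-dimensional linear subspace $H\subset T$ which meets $Z$, near $z$,
only at $z$. The link $\Sigma_\epsilon\cap H$ is a compact subset of
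$T\setminus Z$. So $\Lambda$ extends to a neighbourhood of it, and this
neighbourhood contains $\Sigma_\epsilon\cap H_\delta$ for small $\delta$.

Let $N$ be the open ball of radius $2\epsilon$ about $z$. By (L) and the
conic structure of $(N,D)$, the part of each component of
$q^{-1}(N\setminus D)$ lying over $\Sigma_\epsilon\cap H_\delta$ is non
empty and connected. So $\Lambda$ is constant on this part. Assigning that
value to the whole component, we get a section $\Lambda_z\in\F(N)$ which
has the same germs as $\Lambda$ along $\Sigma_\epsilon\cap H$. The set
$N\cap(T\setminus Z)$ is connected, so $\Lambda_z=\Lambda$ on it by
($*$). Since $T\setminus Z$ is dense in $T$, it follows from ($*$) that
the various $\Lambda_z$ agree with one another along $T$. Thus $\Lambda$
extends to a section of $\F$ over the whole of $T$.

\medskip
{\it Step 5. Conclusion.} The extended section is defined in a
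neighbourhood of $M_0$. By properness, this neighbourhood contains the
preimage $M'$ of a smaller ball $S'\subset S$. The inclusion
$S'\setminus\Delta\subset U$ is a homotopy equivalence, so
$q^{-1}(M'\setminus D)$ is connected. Hence over $M'$ the section is a
constant $\Lambda_0\subset G$.

Now $M'$ contains points of $T\setminus Z$. So $\Lambda_0$ is a set of
meridians which is mapped bijectively onto $R_{12}$, by (\ref{bij}), and
which is stable under conjugation by $G_{12}$, by (\ref{equiv}). On the
other hand, let $\gamma$ and $\gamma'$ be meridians over $(12)$. By (F1)
we have $\gamma'=g\gamma g^{-1}$, where $g$ preserves $\{x_1,x_2\}$.
Replacing $g$ by $g\gamma$ if necessary, we may assume that $g\in G_{12}$.
Therefore $\Lambda_0$ is the set of {\it all} meridians over $(12)$, and
(C) holds.
\end{proof}

\begin{example}
The complete intersections
$$x^2=y^2=z^2=0,\qquad x^2=y^4=0,\qquad xy=x^3+y^5=0$$
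have length $8$, so each of them gives the group $\tB_8$. The point
$x^8=0$ gives $B_8$.
\end{example}

\section{Applications to discriminants}

We keep the notation of the Introduction.

\begin{cor}\label{kpi}
Let $X_0$ be a non reduced zero-dimensional complete intersection germ.

1. The complement $U$ is a $K(\pi,1)$ if and only if $X_0$ has embedding
dimension one.

2. If $r\ge2$, then $G$ contains $\Z^\mu$ as a subgroup of finite index.

3. If $\mu\ge5$, the Milnor fiber $F$ of a reduced equation of $\Delta$
has $H_1(F,\Z)=0$.
\end{cor}

\begin{proof}
For $r=1$, the space $U$ has the homotopy type of the configuration space
of $\mu$ points in $\C$, which is aspherical. For $r\ge2$ the group $G$
has an element of order two, whereas the fundamental group of an
aspherical manifold is torsion free. This proves the first claim.

The subgroup $P$ in the proof of Theorem \ref{algebra} has finite index,
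and it is a central extension of a free abelian group of rank $\mu$ by
$\Z/2$. The squares of lifts of a basis commute, and they generate a free
abelian subgroup of rank $\mu$ and finite index.

Finally, $F$ is homotopy equivalent to the infinite cyclic cover of $U$,
so $\pi_1(F)=[G,G]$. This is a quotient of $[B_\mu,B_\mu]$, which is a
perfect group for $\mu\ge5$ by \cite{GL}.
\end{proof}

The L\^e--Saito theorem says that a hypersurface germ with normal
crossings in codimension one has abelian local fundamental group. The
following result gives the group for a class of hypersurfaces whose
singularities in codimension one are normal crossings and cusps.

\begin{thm}\label{germs}
Let $n\ge3$ and let $h:(\C^n,0)\to(\C^n,0)$ be a finitely
$\mathcal A$-determined germ of degree $\mu\ge2$, with discriminant
$\Delta(h)$. The local fundamental group of $\C^n\setminus\Delta(h)$ at
the origin is $B_\mu$ if $dh(0)$ has corank one, and $\tB_\mu$ if $dh(0)$
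has corank at least two.
\end{thm}

\begin{proof}
The fiber $h^{-1}(0)$ is a complete intersection of length $\mu$ whose
embedding dimension is the corank of $dh(0)$. A stable unfolding
$(\C^{n+k},0)\to(\C^{n+k},0)$ of $h$ is a versal deformation of this fiber
(cf. \cite{MN}). Its discriminant $\Delta$ meets $H=\C^n\times\{0\}$ along
$\Delta(h)$.

By the Mather--Gaffney criterion, the multigerm of $h$ over any
$y\ne0$ close to the origin is stable (cf. \cite{MN}). So the unfolding is
trivial near $(y,0)$, and there the pair $(\C^{n+k},\Delta)$ is the
product of $(H,\Delta(h))$ with $\C^k$. The canonical Whitney
stratification of the pair is preserved by local analytic isomorphisms.
Hence $H$ is transverse to it away from the origin. By Thom's isotopy
lemma, the inclusion
$$(\Sigma_\epsilon\cap H)\setminus\Delta\ \subset\
(\Sigma_\epsilon\cap H_\delta)\setminus\Delta$$
is a homotopy equivalence for $0<\delta\ll\epsilon\ll1$. Since $n\ge3$,
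it follows from (L) that the local fundamental groups of
$H\setminus\Delta(h)$ and of $\C^{n+k}\setminus\Delta$ are isomorphic. The
latter is $B_\mu$ in corank one, and is given by Theorem \ref{main}
otherwise.
\end{proof}

\begin{remark}
The condition $n\ge3$ is needed. For $n=2$ the complement is homotopy
equivalent to the complement of a link in the three-sphere. Its
fundamental group is torsion free, and so is never $\tB_\mu$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADKY} D. Auroux, S. K. Donaldson, L. Katzarkov, M. Yotov,
Fundamental groups of complements of plane curves and symplectic
invariants, Topology 43 (2004).

\bibitem{B1} E. Brieskorn, Die Fundamentalgruppe des Raumes der
regul\"aren Orbits einer endlichen komplexen Spiegelungsgruppe,
Invent. Math. 12 (1971).

\bibitem{B2} E. Brieskorn, Vue d'ensemble sur les probl\`emes de
monodromie, in: Singularit\'es \`a Carg\`ese, Ast\'erisque 7--8 (1973).

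\bibitem{De} P. Deligne, Les immeubles des groupes de tresses
g\'en\'eralis\'es, Invent. Math. 17 (1972).

\bibitem{DL} A. Dimca, A. Libgober, Local topology of reducible divisors,
arXiv preprint, 2003.

\bibitem{GM} M. Goresky, R. MacPherson, Stratified Morse Theory,
Springer, 1988.

\bibitem{GL} E. A. Gorin, V. Ya. Lin, Algebraic equations with continuous
coefficients and some problems of the algebraic theory of braids,
Mat. Sb. 78 (1969).

\bibitem{GH} P. Griffiths, J. Harris, Principles of Algebraic Geometry,
Wiley, 1978.

\bibitem{HL} H. A. Hamm, L\^e D. T., Local generalizations of
Lefschetz--Zariski theorems, J. Reine Angew. Math. 389 (1988).

\bibitem{K} H. Kn\"orrer, Zum $K(\pi,1)$-Problem f\"ur isolierte
Singularit\"aten von vollst\"andigen Durchschnitten,
Compositio Math. 45 (1982).

\bibitem{LS} L\^e D. T., K. Saito, The local $\pi_1$ of the complement of
a hypersurface with normal crossings in codimension 1 is abelian,
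Ark. Mat. 22 (1984).

\bibitem{Lon} M. L\"onne, Fundamental group of discriminant complements of
Brieskorn--Pham polynomials, C. R. Math. Acad. Sci. Paris 345 (2007).

\bibitem{Lo} E. Looijenga, Isolated Singular Points on Complete
Intersections, London Math. Soc. Lecture Note Ser. 77, 1984.

\bibitem{MT} B. Moishezon, M. Teicher, Braid group technique in complex
geometry V: the fundamental group of a complement of a branch curve of a
Veronese generic projection, Comm. Anal. Geom. 4 (1996).

\bibitem{MN} D. Mond, J. J. Nu\~no-Ballesteros, Singularities of Mappings,
Springer, 2020.

\bibitem{N} M. V. Nori, Zariski's conjecture and related problems,
Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem{Se} J.-P. Serre, L'invariant de Witt de la forme
$\mathrm{Tr}(x^2)$, Comment. Math. Helv. 59 (1984).

\bibitem{T} M. Teicher, On the quotient of the braid group by commutators
of transversal half-twists and its group actions,
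Topology Appl. 78 (1997).

\end{thebibliography}

\end{document}
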